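\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\Li}{\operatorname{Li}_2}
\newcommand{\Vol}{\operatorname{Vol}}
\DeclareMathOperator*{\Res}{Res}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\epsilon}
\newcommand{\bra}[1]{\left\langle #1\right\rangle}
\newcommand{\sR}{\mathsf R}
\newcommand{\sD}{\mathsf D}
\newcommand{\sE}{\mathsf E}
\allowdisplaybreaks

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\sloppy

\begin{center}
{\large\bf Volumes of moduli spaces of Klein surfaces, Mirzakhani's recursion\\ and refined topological recursion}

\vspace{20pt}
{\bf Abstract}
\end{center}

\noindent
We prove an exact recursion for the volumes of moduli spaces of bordered hyperbolic surfaces, orientable or not, with no one-sided geodesic shorter than $\eps$. It holds in every topology and for all $\eps\le 2\ln(1+\sqrt2)$, and this range is optimal. Its Laplace transform is the refined topological recursion on the sine curve. We also prove that the refined volumes are symmetric, that they have non-negative coefficients in the refinement parameter, and that they are computed by a measure of non-orientability up to an error which vanishes with $\eps$.

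\section{Introduction}

Let $\M_{g,n}(L_1,\dots,L_n)$ be the moduli space of connected hyperbolic surfaces, orientable or not, with $n\ge1$ labelled geodesic boundaries of lengths $L_i>0$, the first of which is oriented. The Euler characteristic is $\chi=2-2g-n<0$, so that $g\in\frac12\mathbb Z_{\ge0}$. This orbifold carries Norbury's measure \cite{Nor}, which in any pants decomposition reads
\begin{equation}
d\nu=\prod_{\gamma\ \text{two-sided}}d\ell_\gamma\,d\tau_\gamma\prod_{\alpha\ \text{one-sided}}\frac{ds_\alpha}{s_\alpha},
\qquad s_\alpha=\sinh^2\frac{\ell_\alpha}{2}.
\end{equation}
On the orientable component this is the Weil--Petersson measure. The non-orientable component has infinite volume. Following Gendulphe \cite{Gen}, call a one-sided simple closed geodesic {\em short} if its length is less than $\eps$, let $\M^\eps_{g,n}$ be the set of surfaces with no short geodesic, and put
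\begin{equation}
\Vol^\eps_{g,n}(L_1,\dots,L_n)=\nu(\M^\eps_{g,n}).
\end{equation}

For orientable surfaces, Mirzakhani \cite{Mir} computed the volumes recursively, and Eynard and Orantin \cite{EO} identified the Laplace transform of her recursion with the topological recursion on the sine curve. Stanford \cite{Sta} found a non-orientable recursion and matched it with the loop equations of an orthogonal matrix model, and it was extended to any Dyson index in \cite{Web}. However, Stanford's recursion gives $\Vol^\eps_{g,n}$ only up to an error which vanishes with $\eps$, because gluing a pair of pants can create short geodesics.

Garcia-Failde, Gregori and Osuga \cite{GGO} computed the exact volumes for $\chi=-1$. They found a spectral curve whose refined topological recursion \cite{CE,KO} reproduces these volumes at the value $b=1$ of the refinement parameter. The revised version of their paper leaves open the recursion and the correspondence for $\chi<-1$, the symmetry of the refined correlators, and the geometric meaning of $b$. The analogous questions for metric M\"obius graphs are solved in \cite{CGGO}.

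Here we establish the recursion and the correspondence for {\bf all} $(g,n)$, with no error term. We work with arbitrary $b$, and the theorem of \cite{EO} is the case $b=0$. The main step is an inclusion--exclusion over short geodesics in Norbury's McShane identity. It is a one-sided analogue of the twisting of Andersen, Borot and Orantin \cite{ABO}.

\section{Laplace transform}

Put
\[
\sigma=\sinh^2\frac\eps2,\qquad \eps_0=2\ln(1+\sqrt2),\qquad A_\pm=\cosh^2\frac{x\pm L}{4},
\]
so that $\eps\le\eps_0$ means $\sigma\le1$. Mirzakhani's kernels are
\begin{equation}
D(L,x)=L-\ln\frac{A_+}{A_-},\qquad R(L,M,x)=\frac{D(L,x+M)+D(L,x-M)}2 .
\end{equation}
We also need
\begin{equation}\label{defE}
P(L,x)=\ln\frac{\sqrt{A_+A_-}}{\sigma},\qquad
E(L,x)=D(L,x)P(L,x)+\Li\Big(\frac{-\sigma}{A_-}\Big)-\Li\Big(\frac{-\sigma}{A_+}\Big).
\end{equation}
The {\em refined volumes} $V_{g,n}$ are polynomials in $b$, defined as follows. For $\chi=-1$,
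\begin{equation}\label{init}
\begin{gathered}
V_{0,3}=1,\qquad V_{\frac12,2}(L,M)=b\,P(L,M),\\
V_{1,1}(L)=(1+b-b^2)\frac{L^2+4\pi^2}{48}-b^2\Li\Big(-\frac{\cosh^2(L/4)}{\sigma}\Big).
\end{gathered}
\end{equation}
For $\chi\le-2$, with $K=\{1,\dots,n\}$,
\begin{equation}\label{recV}
\begin{split}
L\,V_{g,n+1}(L,L_K)={}&\sum_{m\in K}\int_0^\infty xR(L,L_m,x)\,V_{g,n}(x,L_{K\setminus m})\,dx\\
&+b\int_0^\infty xE(L,x)\,V_{g-\frac12,n+1}(x,L_K)\,dx\\
&+\frac12\int_0^\infty\!\!\int_0^\infty xy\,D(L,x+y)\,H^g_n(x,y,L_K)\,dx\,dy,
\end{split}
\end{equation}
where
\[
H_n^g=(1+b)V_{g-1,n+2}(x,y,L_K)+\sum_{h}\sum_{J\subset K}V_{h,1+|J|}(x,L_J)\,V_{g-h,1+n-|J|}(y,L_{K\setminus J}).
\]
Here $h$ runs over $\frac12\mathbb Z$, and a volume with negative genus or with $\chi\ge0$ is zero. The $V_{g,n}$ grow subexponentially (Appendix \ref{appV}), so their Laplace transforms
\begin{equation}
W_n^g(z_1,\dots,z_n)=\int_{\mathbb R_+^n}V_{g,n}(L_1,\dots,L_n)\prod_{i=1}^nL_i\,e^{-z_iL_i}\,dL_i
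\end{equation}
converge for $\operatorname{Re}z_i>0$. We complete them by
\begin{equation}
W_1^0=0,\qquad W_2^0(z_1,z_2)=\frac1{(z_1+z_2)^2},\qquad W_1^{1/2}(z)=b\,\phi(z),
\end{equation}
where, with $d\mu(a)=\frac12\coth\frac a4\,da$,
\begin{equation}\label{defphi}
\phi(z)=\int_{2\eps}^\infty e^{-az}\,d\mu(a)-\int_0^{2\eps}\sinh(az)\,d\mu(a).
\end{equation}

The next two theorems are our main result.

\begin{theorem}\label{thV}
Let $0<\eps\le\eps_0$. For all $g\in\frac12\mathbb Z_{\ge0}$ and $n\ge1$ with $2g-2+n>0$,
\begin{equation}
\boxed{\ \Vol^\eps_{g,n}=V_{g,n}\big|_{b=1}\ }
\end{equation}
This statement is false for every $\eps>\eps_0$.
\end{theorem}

\begin{proof}
Let $\Theta(X)=\sum_S(-1)^{|S|}$, where $S$ runs over the sets of pairwise disjoint short geodesics of $X$, the empty set included. We prove in Appendix \ref{appV} that, for every $\eps>0$,
\begin{equation}\label{intTheta}
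\int_{\M_{g,n}}\Theta\,d\nu=V_{g,n}\big|_{b=1}.
\end{equation}
If $\eps\le\eps_0$, distinct short geodesics are disjoint (Lemma \ref{collar}). The binomial theorem then shows that $\Theta$ is the indicator function of $\M^\eps_{g,n}$. If $\eps>\eps_0$, then $P(L,M)<0$ for small $L$ and $M$, so it is not a volume.
\end{proof}

\begin{theorem}\label{thW}
For all $b$, all $\eps>0$ and $2g-2+n+1>0$,
\begin{equation}\label{recW}
\boxed{
\begin{aligned}
W^g_{n+1}(z,z_K)={}&\frac1{2\pi i}\int_{c-i\infty}^{c+i\infty}\frac{2\pi\,du}{(z^2-u^2)\sin2\pi u}\,
\bigg[(1+b)\,W^{g-1}_{n+2}(u,u,z_K)\\
&+\sum_h\sum_{J\subset K}W^h_{1+|J|}(u,z_J)\,W^{g-h}_{1+n-|J|}(u,z_{K\setminus J})\\
&+\sum_{m\in K}\frac{4uz_m}{(u^2-z_m^2)^2}\,W^g_n(u,z_{K\setminus m})
-b\,u\,\partial_u\frac{W^{g-1/2}_{n+1}(u,z_K)}{u}\bigg]
\end{aligned}}
\end{equation}
where $0<c<\min(\frac12,\operatorname{Re}z,\operatorname{Re}z_1,\dots,\operatorname{Re}z_n)$ and the unstable terms are included on the right. The integral converges absolutely.
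\end{theorem}

\begin{proof}
In Appendix \ref{appW} we write the kernels and the initial values as integrals along $\operatorname{Re}u=c$, and transform \eqref{init} and \eqref{recV} term by term.
\end{proof}

At $b=0$, \eqref{recV} is Mirzakhani's recursion and the bracket in \eqref{recW} is even in $u$. The right side is then half the residue at $u=0$, which is Theorem 2.1 of \cite{EO}.

\begin{corollary}
Let $b>-1$ and $\mathfrak b=-b/\sqrt{1+b}$. The forms $\omega_{g,n}=(1+b)^{-g}\,W^g_n\,dz_1\cdots dz_n$ obey the refined topological recursion, with contour $\operatorname{Re}u=c$, on the curve
\begin{equation}
\left\{\begin{aligned}
&x(z)=z^2,\qquad y(z)=\frac{\sin2\pi z}{4\pi},\\
&\omega_{\frac12,1}=\frac{\mathfrak b}2\bigg(-2\pi\cot2\pi z+\frac{\sinh2\eps z}{z}
+\sum_{k\ge1}\Big(\frac{e^{2\eps(z-k/2)}}{z-k/2}-\frac{e^{-2\eps(z+k/2)}}{z+k/2}\Big)\bigg)dz .
\end{aligned}\right.
\end{equation}
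This $\omega_{\frac12,1}$ is the one proposed in \cite{GGO}.
\end{corollary}

\begin{proof}
The kernel of \eqref{recW} is $\big(\frac1{z-u}-\frac1{z+u}\big)/\big(2y(u)x'(u)\big)$. Dividing by $(1+b)^g$ removes the factor $1+b$ from the first term. It turns the last two terms into
\[
\sum_m\frac{dx(u)\,dx(z_m)}{(x(u)-x(z_m))^2}\,\omega_{g,n}+\mathfrak b\,dx\;d\Big(\frac{\omega_{g-\frac12,n+1}}{dx}\Big).
\]
Up to the sign convention for $y$, this is the integrand of the refined recursion \cite{KO}. Finally $\omega_{\frac12,1}=-\mathfrak b\,\phi\,dz$, and the series follows from \eqref{phicot} by expanding $1/(e^{a/2}-1)$.
\end{proof}

The contour separates $z$, the $z_m$ and the positive zeros of $y$ from their negatives and from $0$. In \cite{GGO} the correlators are instead series, divergent in general, which are inverted term by term. We make no claim about those series. For $\chi=-1$ the two procedures give the same volumes.

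\begin{theorem}\label{thS}
For all $b$ and all $\eps>0$, the $V_{g,n}$ and the $W_n^g$ are symmetric functions. Moreover
\begin{equation}\label{expand}
V_{g,n}=\sum_{k=0}^{\lfloor g\rfloor}(1+b)^k\,b^{2g-2k}\,V^{(k)}_{g,n},
\end{equation}
with $V^{(k)}_{g,n}$ independent of $b$. If $\eps\le\eps_0$, every $V^{(k)}_{g,n}$ is non-negative and non-decreasing in each length.
\end{theorem}

\begin{proof}
The expansion follows from \eqref{init} and \eqref{recV} by induction. Symmetry is proved in Appendix \ref{appS}, and positivity in Appendix \ref{appP}.
\end{proof}

As before, $V_{\frac12,2}$ shows that positivity fails for $\eps>\eps_0$.

To interpret $b$, we adapt the measures of non-orientability of \cite{LaC,CD,CGGO}. Let $\chi(X)\le-2$. A {\em piece} at the $i$-th boundary is an embedded subsurface $\Pi$ with geodesic boundary, containing that boundary, which is a pair of pants or a M\"obius strip minus a disc. Let $x$, or $x$ and $y$, be the lengths of its boundaries interior to $X$. Its {\em gap} is
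\[
G(\Pi)=\begin{cases}
R(L_i,L_m,x)&\text{for pants which also contain the $m$-th boundary},\\
D(L_i,x+y)&\text{for the other pants},\\
D(L_i,x)&\text{for a M\"obius piece}.
\end{cases}
\]
Its {\em weight} $w(\Pi)$ is $b$ for a M\"obius piece. For pants it is $1$, unless $X$ is non-orientable and $X\setminus\Pi$ is connected with two new boundaries. In that case it is $b$ if $X\setminus\Pi$ is orientable, and $(1+b)/2$ otherwise. Define $\rho$, multiplicative over connected components, by
\begin{equation}\label{defrho}
\rho(X)=\frac1{L_1+\dots+L_n}\sum_{i=1}^n\ \sum_{\Pi\text{ at }i}w(\Pi)\,G(\Pi)\,\rho(X\setminus\Pi).
\end{equation}
For $\chi=-1$, put $\rho=1$ on orientable surfaces and $\rho=b$ on the M\"obius strip minus a disc. On the one-holed Klein bottle put $\rho=b\kappa+b^2(1-\kappa)$, where $\kappa=D(L,2\ell_\gamma)/L$ and $\gamma$ is the interior two-sided simple closed geodesic.

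\begin{theorem}\label{thM}
The function $\rho$ is independent of $\eps$, and is a polynomial in $b$ with non-negative coefficients. It equals $1$ at $b=1$, and it is the indicator of orientability at $b=0$. As $\eps\to0$, coefficientwise in $b$,
\begin{equation}\label{eqM}
V_{g,n}=\int_{\M^\eps_{g,n}}\rho\,d\nu+O\big(\eps^2|\ln\eps|^{2g-1}\big).
\end{equation}
\end{theorem}

\begin{proof}
In Appendix \ref{appM} we extend $\rho$ from $\M^\eps_{g,n}$ to a signed weight on $\M_{g,n}$ whose integral is exactly $V_{g,n}$, and we bound the added part.
\end{proof}

\subsection{Examples}

For the projective plane with three holes, at $b=1$,
\[
L_1\Vol^\eps_{\frac12,3}=\int_0^\infty x\big[R(L_1,L_2,x)P(x,L_3)+R(L_1,L_3,x)P(x,L_2)+E(L_1,x)\big]\,dx .
\]
When the lengths tend to zero, \eqref{RT}, \eqref{tests} and \eqref{zeta} evaluate this as
\begin{equation}
\Vol^\eps_{\frac12,3}(0,0,0)=42\,\zeta(3)-4\pi^2\ln\Big(2\sinh\frac\eps2\Big)-2\int_0^\eps\ell^2\coth\frac\ell2\,d\ell .
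\end{equation}

At large lengths, the leading terms of $D$, $P$ and $E$ are $(L-x)_+$, $\frac12\max(L,x)$ and $\frac L2(L-x)_+$. With these kernels, \eqref{recV} is the volume recursion of \cite{CGGO}, whose volumes are half of ours.

\section{Conclusion}

The correspondence between Mirzakhani's recursion and topological recursion extends exactly to all bordered Klein surfaces, for the whole range of cutoffs considered in \cite{GGO}. The cutoff enters the spectral curve only through $\omega_{\frac12,1}$. For $\eps>\eps_0$ the recursion computes the signed volumes \eqref{intTheta}.

We have not treated closed surfaces. We also do not know a natural non-negative weight for which \eqref{eqM} holds with no error term, although Theorem \ref{thS} shows that signs are no obstruction.

\appendix

\section{Recursion for the volumes}\label{appV}

Throughout the appendices,
\[
\theta(x)=\tanh\frac x4,\qquad \eta(x)=\frac{1-\theta(x)}2=\frac1{1+e^{x/2}},\qquad \lambda_L=\frac{L^2+4\pi^2}6,\qquad\delta=2\eps .
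\]
Cutting along a one-sided geodesic of length $\ell$ creates one boundary of length $a=2\ell$. It preserves connectedness and $\chi$. With $s=\sinh^2(a/4)$ we have $ds/s=d\mu(a)$.

\subsection*{The kernels}

Direct computation gives $D(0,x)=0$ and
\begin{equation}\label{dD}
\partial_LD(L,x)=\eta(x+L)+\eta(x-L)=1-\frac{\sinh\frac x2}{\cosh\frac x2+\cosh\frac L2},
\end{equation}
as well as
\begin{equation}\label{RT}
R(L,a,x)=L-\ln\frac{s+A_+}{s+A_-}=D(L,x)+T(s),\qquad T(s)=\ln\frac{1+s/A_-}{1+s/A_+}.
\end{equation}
Hence $E=DP-\int_0^\sigma T\,ds/s$, and
\begin{equation}\label{TT}
T(s)+T(s')=L-D(L,x)\qquad\text{when }ss'=A_+A_- .
\end{equation}
For $0<c\le\frac12$ we have $\eta(x)\le e^{-cx}$ on $\mathbb R$. Also $0\le T(s)\le s(A_-^{-1}-A_+^{-1})\le sL/A_-$. Therefore
\begin{equation}\label{bounds}
\begin{gathered}
D\le2Le^{c(L-x)},\qquad R\le2Le^{c(L+M-x)},\\
\int_0^\sigma T\,\frac{ds}s\le4\sigma Le^{c(L-x)},\qquad |P|\le L+x+|\ln\sigma| .
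\end{gathered}
\end{equation}
By induction, \eqref{recV} converges and $V_{g,n}=O(e^{c\sum L_i})$ for every $c>0$. This is what we call subexponential growth.

\subsection*{Euler characteristic $-1$}

We use the following descriptions from \cite{Nor}.

(a) A M\"obius strip minus a disc, with boundary lengths $L$ and $x$, has exactly two interior simple closed geodesics. They are one-sided, they intersect, and $ss'=A_+A_-$.

(b) A one-holed Klein bottle has one interior two-sided simple closed geodesic $\gamma$. Its one-sided simple closed geodesics form a sequence $(\alpha_j)_{j\in\mathbb Z}$, and $\alpha_j,\alpha_k$ are disjoint exactly when $|j-k|=1$. With $C=\cosh(L/4)$,
\begin{equation}\label{klein}
s_{j-1}s_{j+1}=(C^2+s_j)^2,\qquad s_j+s_{j+1}+C^2=2\sqrt{s_js_{j+1}}\,\cosh\frac{\ell_\gamma}2 .
\end{equation}
The first relation is (a) in the complement of $\alpha_j$, and the second is the trace identity for the boundary $\alpha_j^2\alpha_{j+1}^2$. In particular $\ln s_j$ is convex in $j$.

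\begin{lemma}\label{collar}
If two distinct one-sided simple closed geodesics $\alpha,\beta$ of a bordered surface $X$ intersect, then $\max(s_\alpha,s_\beta)>1$.
\end{lemma}

\begin{proof}
Based at an intersection point, $\alpha$ and $\beta$ generate a non-cyclic subgroup of the free group $\pi_1(X)$, so a free group of rank two. The convex core of the corresponding cover is non-orientable with $\chi=-1$. Both geodesics lift to it with the same lengths, and the lifts are simple, one-sided and intersecting. In case (a), $ss'>1$. In case (b) their indices satisfy $j<i<k$ for some $i$, and convexity gives
\[
\max(s_j,s_k)\ge\max(s_{i-1},s_{i+1})\ge C^2+s_i>1 .\qedhere
\]
\end{proof}

We now check \eqref{intTheta} for $\chi=-1$; for $\sigma\le1$ these values are those of \cite{Mir,Sta,GGO}. In cases (a) and (b), the only non-trivial boundary-preserving isometry of a generic surface is a reflection. It reverses the boundaries, so there is no orbifold factor.

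In case (a) the moduli space is $0<s\le\sqrt{A_+A_-}$, and for every $\sigma>0$,
\begin{equation}\label{intP}
\int\Theta\,d\nu=\int_0^{\sqrt{A_+A_-}}\big(1-\mathbf 1_{s<\sigma}-\mathbf 1_{s'<\sigma}\big)\frac{ds}s=P(L,x).
\end{equation}
The integrand has constant sign.

In case (b) the short $\alpha_j$ are consecutive, by convexity. If there are $m\ge1$ of them, then $\Theta=1-m+(m-1)=0$. A fundamental domain is $s_0\le s_1\le s_{-1}$, that is $s_0\le s_1\le C^2+s_0$, and there $\alpha_0$ is the shortest. So
\[
\int\Theta\,d\nu=\int_\sigma^\infty\ln\Big(1+\frac{C^2}{s_0}\Big)\frac{ds_0}{s_0}=-\Li(-C^2/\sigma).
\]
The one-holed torus contributes $\lambda_L/8$ and the pair of pants contributes $1$. This agrees with \eqref{init} at $b=1$.

\subsection*{Inclusion--exclusion}

Let $\chi(X)\le-2$, and let $L$ be the length of the first boundary. The identity of Mirzakhani \cite{Mir} and Norbury \cite[Theorem 2]{Nor} expresses $L$ as a sum over the pieces at that boundary. Pants contribute their gap. A M\"obius piece contributes $R(L,a,x)+R(L,a',x)-L$, where $a/2$ and $a'/2$ are the lengths of its one-sided geodesics. By \eqref{RT} and \eqref{TT} this equals $D(L,x)$. Thus
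\begin{equation}\label{mcshane}
L=\sum_\Pi G(\Pi).
\end{equation}

\begin{lemma}
Put $G^\eps=G$ for pants, and for a M\"obius piece put
\[
G^\eps(\Pi)=D(L,x)-\sum_{\alpha\subset\Pi\ {\rm short}}\big(D(L,x)+T(s_\alpha)\big).
\]
Then, for every $\eps>0$,
\begin{equation}\label{key}
L\,\Theta(X)=\sum_\Pi G^\eps(\Pi)\,\Theta(X\setminus\Pi).
\end{equation}
\end{lemma}

\begin{proof}
Let $S$ be one of the finitely many sets in the definition of $\Theta(X)$, and apply \eqref{mcshane} to $X\setminus S$. The pieces of $X\setminus S$ at the first boundary are of two kinds.
\begin{itemize}
\item Those containing no boundary created by $S$ are the pieces $\Pi$ of $X$ disjoint from $S$. Their gap is $G(\Pi)$.
\item Since $\chi\le-2$, each of the others contains exactly one such boundary. It is a pair of pants $\Pi\setminus\alpha$, where $\alpha\in S$ and $\Pi$ is a M\"obius piece of $X$ disjoint from $S\setminus\{\alpha\}$. Its gap is $R(L,2\ell_\alpha,x)=D(L,x)+T(s_\alpha)$.
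\end{itemize}
Multiply by $(-1)^{|S|}$ and sum over $S$. For a fixed $\Pi$ of the first kind, the signs add up to $\Theta(X\setminus\Pi)$. For a fixed pair $(\Pi,\alpha)$, they add up to $-\Theta(X\setminus\Pi)$.
\end{proof}

\subsection*{Integration}

We integrate \eqref{key} by unfolding to the moduli space of pairs $(X,\Pi)$, as in \cite{Mir}. Take Fenchel--Nielsen coordinates adapted to $\Pi$. Then $\nu$ is the product of the orbifold measures of $\Pi$ and of the components of $X\setminus\Pi$, with $d\ell\,d\tau$ for each cut curve. The twist integrates to $\ell$, and $\Theta$ is multiplicative over components. It remains to count the gluings.

If $\Pi$ is a pair of pants, the first boundary orients it, and so orients the new boundaries of $X\setminus\Pi$. With one cut curve this gives the first line of \eqref{recV}. With two cut curves there is a factor $\frac12$ for ordering them. If moreover $X\setminus\Pi$ is connected, its moduli space records only one of the two orientations. There are then two gluings, which gives the factor $2=1+b$ in $H_n^g$.

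If $\Pi$ is a M\"obius piece, choose an orientation of the cut curve. This doubles both the space of pairs $(X,\Pi)$ and the moduli space of $\Pi$, so the net factor is $1$. By \eqref{intP}, and because $s\mapsto s'$ preserves the measure $ds/s$, the kernel is
\[
\int_0^{\sqrt{A_+A_-}}G^\eps\,\frac{ds}s=DP-\int_0^\sigma T\,\frac{ds}s=E(L,x).
\]

The same integral of $|G^\eps|$ is at most $D|P|+\int_0^\sigma T\,ds/s$. Running the computation first with absolute values, \eqref{bounds} shows by induction that $\int|\Theta|\,d\nu$ is finite and grows subexponentially. This justifies the unfolding. So $\int\Theta\,d\nu$ satisfies \eqref{recV} with $b=1$, which proves \eqref{intTheta}.

\section{Laplace transform of the recursion}\label{appW}

For $0<c<\frac12$ and $F$ of polynomial growth on $\operatorname{Re}u=c$, write
\[
\bra F=\frac1{2\pi i}\int_{c-i\infty}^{c+i\infty}\frac{4\pi\sinh Lu}{u\sin2\pi u}\,F(u)\,du .
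\]
The kernel decays exponentially on the contour, which justifies the exchanges of integrals below. From the classical integral $\eta(x)=\frac1{2\pi i}\int\frac{2\pi e^{-xu}}{\sin2\pi u}du$ and \eqref{dD}, we get
\begin{equation}\label{DR}
D(L,x)=\bra{e^{-xu}},\qquad R(L,M,x)=\bra{\cosh(Mu)\,e^{-xu}}.
\end{equation}
Suppose that $F$ is even and meromorphic in $|\operatorname{Re}u|\le c$, with finitely many poles and polynomial growth. Then the integrand is odd, so
\begin{equation}\label{even}
\bra F=\sum_{|\operatorname{Re}u|<c}\Res\ \frac{2\pi\sinh Lu}{u\sin2\pi u}\,F(u),
\qquad \frac{2\pi\sinh Lu}{u\sin2\pi u}=\frac Lu\big(1+\lambda_Lu^2+\cdots\big).
\end{equation}
In particular $\bra F=LF(0)$ when $F$ has no pole.

\begin{lemma}
For every $\eps>0$,
\begin{align}
L\,P(L,x)&=\bra{\phi(u)\cosh xu+\tfrac12\big(x+\tfrac1u\big)e^{-xu}},\label{idP}\\
E(L,x)&=\bra{\phi(u)e^{-xu}+\tfrac12\big(x+\tfrac1u\big)e^{-xu}},\label{idE}\\
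-L\Li(-C^2/\sigma)-L\lambda_L/8&=\tfrac12\bra{\phi^2-\phi'+\phi/u}.\label{idK}
\end{align}
\end{lemma}

The term $\bra{(x+1/u)e^{-xu}}$ is Stanford's crosscap kernel \cite{Sta}.

\begin{proof}
Both sides of \eqref{idP} vanish at $L=0$, so we compare their derivatives. Write $-\sinh au=e^{-au}-\cosh au$ in \eqref{defphi}. By \eqref{dD}, \eqref{DR} and \eqref{even},
\[
\partial_L\bra{\phi\cosh xu}=\frac{J(x+L)+J(x-L)}2,\qquad
J(t)=\int_0^\infty\Big(\mathbf 1_{a>\delta}-\frac{\sinh\frac a2}{\cosh\frac a2+\cosh\frac t2}\Big)d\mu(a).
\]
We have $\sinh\frac a2\,d\mu=\frac12(1+\cosh\frac a2)\,da$ and $\int_0^\infty da/(\cosh\frac a2+\cosh\frac t2)=t/\sinh\frac t2$. Hence $J(t)=\frac t2\theta(t)-\ln4\sigma$. Next, with $\theta_\pm=\theta(x\pm L)$,
\[
\partial_L\bra{\frac x2e^{-xu}}=\frac x2-\frac x4(\theta_++\theta_-),\qquad
\partial_L\bra{\frac{e^{-xu}}{2u}}=\ln\big(4\sqrt{A_+A_-}\big)-\frac x2 ,
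\]
where the second formula uses $e^{-xu}/u=\int_x^\infty e^{-yu}dy$. The three terms add up to $P+\frac L4(\theta_+-\theta_-)=\partial_L(LP)$. This proves \eqref{idP}.

For \eqref{idE}, note first that
\begin{equation}\label{Ealt}
E(L,x)=LP(L,x)-\int_\sigma^\infty\big(L-R(L,a,x)\big)\frac{ds}s .
\end{equation}
Indeed, $\sigma\partial_\sigma$ of either side is $-R(L,\delta,x)$, and the two sides agree at $\sigma=\sqrt{A_+A_-}$ by \eqref{TT}. By \eqref{even},
\[
\bra{\sinh xu\,\sinh au}=0,\qquad \bra{e^{-au}\sinh xu}+R(L,a,x)=\bra{\cosh((x-a)u)}=L .
\]
So the integral in \eqref{Ealt} equals $\bra{\phi\sinh xu}$, and \eqref{idE} follows from \eqref{idP}.

Let $U$ be the right side of \eqref{idK}. Since $\sigma\partial_\sigma\phi=-\cosh\delta u$,
\[
\sigma\partial_\sigma U=-\bra{\phi\cosh\delta u-\frac\delta2\sinh\delta u+\frac{\cosh\delta u}{2u}}=-LP(L,\delta)=-L\ln\Big(1+\frac{C^2}\sigma\Big).
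\]
Here we used \eqref{idP} and $\bra{\delta\cosh\delta u-u^{-1}\sinh\delta u}=0$. The left side of \eqref{idK} has the same derivative. It therefore suffices to show that $U\to-L\lambda_L/8$ as $\delta\to\infty$.

We have $d\mu=\frac{da}2+\frac{da}{e^{a/2}-1}$ and $\int_0^\infty\frac{\sinh au}{e^{a/2}-1}da=\frac1{2u}-\pi\cot2\pi u$. So for $0<\operatorname{Re}u<\frac12$,
\begin{equation}\label{phicot}
\phi(u)=\pi\cot2\pi u-\frac{\sinh\delta u}{2u}+\int_\delta^\infty\frac{\cosh au}{e^{a/2}-1}\,da .
\end{equation}
Take $c<\frac14$. The last term and its derivative are $O(\delta e^{-\delta(1/2-c)})$, and the middle term is $O(e^{c\delta})$. So the last term contributes $o(1)$ to $U$. Dropping it, and writing $q=\pi\cot2\pi u$, the function $\phi^2-\phi'+\phi/u$ becomes $F_0(u)+F_1(u)-F_1(-u)$, where
\begin{align*}
F_0&=q^2-q'+\frac qu+\frac{\sinh^2\delta u}{4u^2}=\frac5{4u^2}-\frac{2\pi^2}3+\frac{\delta^2}4+O(u^2),\\
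F_1&=\frac{e^{\delta u}}{4u}\Big(\delta-2q-\frac2u\Big)=-\frac3{4u^2}-\frac\delta{2u}+\frac{\pi^2}3-\frac{\delta^2}8+O(u).
\end{align*}
The function $F_0$ is even, so $\bra{F_0}=L\big(\frac54\lambda_L-\frac{2\pi^2}3+\frac{\delta^2}4\big)$. Clearly $\bra{F_1(-u)}\to0$. Moving the contour to $\operatorname{Re}u=-c$ picks up the full residue at $0$, and gives $\bra{F_1}=L\big(-\frac32\lambda_L+\frac{2\pi^2}3-\frac{\delta^2}4\big)+o(1)$. Thus $2U\to-L\lambda_L/4$.
\end{proof}

We can now prove Theorem \ref{thW}. Substitute \eqref{DR} and \eqref{idE} in \eqref{recV}. The integrals over $x$ and $y$ become Laplace transforms at $u$, and we obtain $LV_{g,n+1}=\bra Q$ for a function $Q(u,L_K)$. Transform $Q$ in $L_K$, using
\[
\int_0^\infty2Me^{-z_mM}\cosh Mu\,dM=2W_2^0(u,z_m)+\frac{4uz_m}{(u^2-z_m^2)^2},\qquad
\Big(x+\frac1u\Big)e^{-xu}=-u\,\partial_u\frac{e^{-xu}}u .
\]
The transform of $2Q$ is then the square bracket of \eqref{recW}.

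The same holds for $\chi=-1$. For $V_{0,3}$ take $Q=\cosh((L_1-L_2)u)$. For $V_{\frac12,2}$ use \eqref{idP}. For $V_{1,1}$, \eqref{even} and \eqref{idK} allow us to take
\[
2Q=\frac{1+b}{4u^2}+b^2\Big(\phi^2-u\,\partial_u\frac\phi u\Big).
\]
In all cases, $\int_0^\infty e^{-zL}\sinh Lu\,dL=u/(z^2-u^2)$ then gives \eqref{recW}.

\section{Symmetry}\label{appS}

We apply the recursion twice, as is done for Airy structures in \cite{ABCO}. At $b=0$ and at $b=1$ all the $V_{g,n}$ are symmetric, being integrals over moduli spaces. For $\chi\ge-2$ and $n\ge2$ we have $g\le1$, so by \eqref{expand} these two values determine $V_{g,n}$. This starts an induction on $-\chi$, in which it suffices to exchange the first two variables.

Put $\sR=xR(L,M,x)/L$, $\sD=xyD(L,x+y)/L$ and $\sE=xE(L,x)/L$, and define
\begin{align*}
X_1(L,M;N,x)&=\int_0^\infty\big[\sR(L,M,r)\sR(r,N,x)+\sR(L,N,r)\sR(M,r,x)+\sD(L,r,x)\big]dr,\\
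X_2(L,M;x,y)&=\int_0^\infty\big[\sR(L,M,r)\sD(r,x,y)+\sD(L,r,y)\sR(M,r,x)+\sD(L,r,x)\sR(M,r,y)\big]dr,\\
X_3(L,M;x)&=\int_0^\infty\big[\sR(L,M,r)\sE(r,x)+\sE(L,r)\sR(M,r,x)+\sD(L,r,x)P(M,r)\big]dr .
\end{align*}
These are continuous and decay exponentially in $x$ and $y$. To see this, use \eqref{bounds} with a larger $c$ for the first factor of each product than for the second.

\begin{lemma}
Let $2g+n\ge3$, and suppose that the refined volumes with $-\chi<2g+n$ are symmetric. Then, modulo functions symmetric in $L$ and $M$,
\begin{equation}\label{twice}
\begin{split}
V_{g,n+2}(L,M,L_K)\equiv{}&\sum_m\int X_1(L,M;L_m,x)V_{g,n}(x,L_{K\setminus m})\,dx+\frac12\iint X_2\,H^g_n\,dx\,dy\\
&+b\int X_3(L,M;x)V_{g-\frac12,n+1}(x,L_K)\,dx .
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
For a compactly supported measure $t$ on $(0,\infty)$ of mass $|t|$, form the formal series
\[
v(L)=\sum_{g,n}\frac{\hbar^{2g-1+n}}{n!}\int V_{g,n+1}(L,\cdot)\,dt^{\otimes n},
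\]
and let $\nabla_x$ be the derivative in $t$ along the Dirac mass at $x$. The recursion reads $v=\hbar\mathcal F$, with
\begin{align*}
\mathcal F(L)={}&\frac{|t|^2}2+b\int P(L,N)\,dt(N)+V_{1,1}(L)+\int\Big[\int\sR(L,N,x)\,dt(N)+b\,\sE(L,x)\Big]v(x)\,dx\\
&+\frac12\iint\sD(L,x,y)\big[v(x)v(y)+(1+b)\nabla_yv(x)\big]\,dx\,dy .
\end{align*}
Put $\Lambda_L(x)=\int\sR(L,N,x)dt(N)+b\,\sE(L,x)+\int\sD(L,x,y)v(y)dy$, and
\[
\mathcal D_L=\int dx\,\Lambda_L(x)\nabla_x+\frac{1+b}2\iint dx\,dy\,\sD(L,x,y)\nabla_x\nabla_y .
\]
Apply $\nabla_M$ to $v(L)=\hbar\mathcal F(L)$. Up to order $\hbar^{2g+n}$, the hypothesis lets us replace $\nabla_Mv(x)$ by $\nabla_xv(M)$ on the right. Using $v=\hbar\mathcal F$ again, we get
\[
\nabla_Mv(L)=\hbar\big[|t|+bP(L,M)\big]+\hbar^2\Big[\int\sR(L,M,r)\mathcal F(r)\,dr+\mathcal D_L\mathcal F(M)\Big].
\]
Write $v_k=\nabla^{k-1}v$ and $\sD_L=\sD(L,\cdot,\cdot)$. The terms of $\mathcal D_L\mathcal F(M)$ in which every derivative falls on $v$ are the integrals of
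\[
\Lambda_L\Lambda_Mv_2+\frac{1+b}2(\Lambda_L\sD_M+\sD_L\Lambda_M)v_3+\frac{1+b}2\sD_L\sD_Mv_2v_2+\frac{(1+b)^2}4\sD_L\sD_Mv_4 ,
\]
where each $v_2$ in the third term takes one variable from each kernel. This is symmetric in $L$ and $M$. The terms without $v$ have order at most $\hbar^2$. In the remaining terms, the coefficients of $dt(N)\,v(x)$, of $\frac12[v(x)v(y)+(1+b)v_2(x,y)]$ and of $b\,v(x)$ are $X_1$, $X_2$ and $X_3$.
\end{proof}

It remains to show that the $X_i$, which do not depend on $b$, are symmetric in $L$ and $M$. Let $e_p(x)=\sinh(px)/x$ and $w_p=2\pi/(p\sin2\pi p)$. For small positive $p\ne q$, \eqref{DR} and \eqref{even} give
\begin{equation}\label{tests}
\begin{gathered}
\int\sR(L,M,x)\,dx=\lambda_L+\frac{M^2}2,\qquad
\int\sR(L,M,x)e_p(x)\,dx=w_pe_p(L)\cosh pM-\frac1p,\\
\iint\sD(L,x,y)e_p(y)\,dx\,dy=\frac{w_pe_p(L)}{p^2}-\frac{\lambda_L}p-\frac1{p^3},\\
\iint\sD(L,x,y)e_p(x)e_q(y)\,dx\,dy=\frac1{pq}+\frac{qw_pe_p(L)-pw_qe_q(L)}{p^2-q^2}.
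\end{gathered}
\end{equation}
Using $\cosh pr=\partial_pe_p(r)$, we deduce
\begin{align*}
\int X_1e_p\,dx={}&-\frac{L^2+M^2+N^2+4\pi^2}{2p}-\frac1{p^3}-\frac{w_p\cosh pN}p+\frac{w_p(e_p(L)+e_p(M))}{p^2}\\
&+w_p\,\partial_p\big(w_pe_p(L)e_p(M)\cosh pN\big),\\
\iint X_2e_pe_q\,dx\,dy={}&\frac{L^2+M^2+4\pi^2}{2pq}+Y(p,q)+Y(q,p),
\end{align*}
where
\begin{align*}
Y(p,q)={}&\frac1{p^3q}-\frac{qw_p}{p(p^2-q^2)}-\frac{w_p(e_p(L)+e_p(M))}{p^2q}+w_p\,\partial_p\frac{qw_pe_p(L)e_p(M)}{p^2-q^2}\\
&+\frac{p^2+q^2}{(p^2-q^2)^2}\,w_pw_q\,e_p(M)e_q(L).
\end{align*}
Both integrals are symmetric in $L$ and $M$. Continue them analytically to imaginary $p$ and $q$. Since the sine transform is injective, $X_1$ and $X_2$ are symmetric.

For $X_3$ we use the geometry. Let $\Delta(x)=X_3(L,M;x)-X_3(M,L;x)$. Take $g=\frac12$ and $b=1$ in \eqref{twice}. All the volumes are then symmetric by \eqref{intTheta}, so
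\[
\int_0^\infty\Delta(x)\,V_{0,n+1}(x,L_K)\,dx=0\qquad(n\ge2).
\]
The Weil--Petersson volume $V_{0,n+1}$ is an even polynomial in $x$ of degree exactly $2n-4$ \cite{Mir}. So all even moments of $\Delta$ vanish. The cosine transform of $\Delta$ is analytic in a strip around $\mathbb R$, hence it is zero, and $\Delta=0$. This completes the induction.

\section{Positivity}\label{appP}

Let $\sigma\le1$. The $V^{(k)}_{g,n}$ are symmetric, so it suffices to show by induction that they are non-negative and non-decreasing in the first variable.

For $\chi=-1$ only $V^{(0)}_{1,1}=-\Li(-C^2/\sigma)-\lambda_L/8$ needs a check. At $L=0$ it is at least $-\Li(-1)-\pi^2/12=0$. With $y=L/4$, its derivative is at least $\frac12\tanh y\,\ln(1+\cosh^2y)-\frac y6$. This is non-negative because
\[
\ln(1+\cosh^2y)\ge\ln(2\cosh y)\ge\max(\ln2,y)\ge\frac{1+y}3\ge\frac{y\coth y}3 .
\]

By \eqref{dD}, $D(L,x)/L$ is non-negative and non-decreasing in $L$ for $x\ge0$. This deals with the last line of \eqref{recV}. For the other two lines, note that a non-negative non-decreasing function of $x$ is a positive superposition of the functions $\mathbf 1_{x\ge t}$. So it suffices to prove the following for $k=R$ and $k=E$, and for all $t\ge0$:
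\[
\Gamma(L)=\int_t^\infty x\,k\,dx\quad\text{is convex on $L\ge0$, and}\quad \Gamma'(0)\ge0 .
\]
Indeed $\Gamma(0)=0$, so $\Gamma(L)/L$ is then non-negative and non-decreasing.

For $k=R$, the function $\Gamma'$ is positive and even. It is also convex, since $\Gamma'''=\frac12\sum_{\pm,\pm}(\eta-t\eta')(t\pm M\pm L)>0$. Hence it is non-decreasing for $L\ge0$.

The kernel $E$ takes negative values. Since $E=E|_{\sigma=1}+\int_\sigma^1R(L,a,x)\,ds/s$, we may assume $\sigma=1$. Differentiating \eqref{Ealt} gives
\[
\partial_LE=\Phi(x+L)+\Phi(x-L)+\frac L2\big(\eta(x-L)-\eta(x+L)\big),
\]
where
\[
\Phi(x)=\ln\cosh\frac x4-\frac{\theta(x)}2\ln\Big(1+\cosh^2\frac x4\Big).
\]

{\em Convexity.} We have
\[
\Phi'=\frac\eta2\Big[\frac{\theta(2+\theta)}{2-\theta^2}-\frac{1+\theta}2\ln\Big(1+\frac1{1-\theta^2}\Big)\Big].
\]
For $\theta\le\frac45$ the first term in the bracket is at most $2$. For $\theta\ge\frac45$ it is at most $3$, and the subtracted term is at least $\frac9{10}\ln\frac{34}9>1$. So $\Phi'\le\eta$ on $\mathbb R$.

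Put $I_f(y)=tf(t+y)+\int_{t+y}^\infty f$. Integration by parts gives
\[
\Gamma''(L)=-\int_{-L}^LI_{\Phi'}+\frac12\int_{-L}^LI_\eta+\frac L2\big(I_\eta(L)+I_\eta(-L)\big).
\]
By \eqref{dD}, $I_\eta(y)+I_\eta(-y)$ is non-decreasing for $y\ge0$, so the third term is at least the second. Hence $\Gamma''\ge\int_{-L}^LI_{\eta-\Phi'}\ge0$.

{\em The slope at $0$.} We have $\Gamma'(0)=\int_t^\infty2x\Phi\,dx$. With $z=1-\theta^2$, we can write $2\Phi=-(1-\theta)\ln z-\theta\ln(1+z)$. Since $\ln(1+z)\le z-\frac3{10}z^2$ on $[0,1]$, for $x\ge0$ we get
\[
2\Phi\ge\Psi:=-(1-\theta)\ln z-\theta\big(z-\tfrac3{10}z^2\big)=\theta(1-\theta)f(\theta),
\]
where
\[
f(\theta)=\frac{-7+3\theta-3\theta^2+2\theta^3}{10}+\sum_{j\ge3}\frac{\theta^{2j-1}}j .
\]
The function $f$ is increasing, so $\Psi$ changes sign once, from negative to positive. It is therefore enough to check that $\int_0^\infty x\Psi\,dx\ge0$.

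Put $y=x/4$ and use $-\ln z=2y-\ln4+2\ln(1+e^{-2y})$. The three terms give
\begin{equation}\label{zeta}
-\int_0^\infty y(1-\theta)\ln z\,dy=\frac34\zeta(3)-\frac{\pi^2}{12}\ln2+\frac18\zeta(3)>0.48 .
\end{equation}
On the other hand $dz/dy=-2\theta z$, so
\[
\int_0^\infty y\,\theta\big(z-\tfrac3{10}z^2\big)dy=\frac12-\frac3{10}\cdot\frac16=0.45 .
\]
This completes the proof of Theorem \ref{thS}.

\section{The measure of non-orientability}\label{appM}

By \eqref{mcshane}, formula \eqref{defrho} is a convex combination of the polynomials $w(\Pi)\rho(X\setminus\Pi)$, whose degree is at most $2g$. So the first claims of Theorem \ref{thM} follow by induction. For the claim at $b=0$, note that if $X$ is non-orientable, then $w(\Pi)=b$ or $X\setminus\Pi$ has a non-orientable component.

Let $\sigma\le1$, so that $\Theta$ is the indicator of $\M^\eps_{g,n}$. Define $\rho^\eps$ by \eqref{defrho} with $G^\eps$ in place of $G$. For $\chi=-1$ take $\rho^\eps=\Theta\rho$, except on the Klein bottle, where $\rho^\eps=b^2\Theta+(b-b^2)\kappa$. By induction, $\rho^\eps=\rho$ on $\M^\eps_{g,n}$.

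The Klein bottle is a pair of pants glued to itself, so $\ell_\gamma$ has distribution $\frac12\ell\,d\ell$ under $\nu$. Hence $\int\kappa\,d\nu=L^{-1}\bra{1/(8u^2)}=\lambda_L/8$, and $\int\rho^\eps d\nu$ is given by \eqref{init} when $\chi=-1$. For $\chi\le-2$ we unfold as in Appendix \ref{appV}. When $X\setminus\Pi$ is connected with two new boundaries, the weights of the two gluings add up to $1+b$. So the pieces at the $i$-th boundary give the right side of \eqref{recV}, which is $L_iV_{g,n}$ by symmetry. Therefore
\begin{equation}
\int_{\M_{g,n}}\rho^\eps\,d\nu=V_{g,n}.
\end{equation}

It remains to bound $r=\rho^\eps-\Theta\rho$, which is supported outside $\M^\eps_{g,n}$. Let $\|\cdot\|$ be the sum of the absolute values of the coefficients in $b$, and put $\xi=1+|\ln\sigma|$. The bounds below are uniform in $\sigma\le1$, with constants subexponential in the lengths. By \eqref{bounds}, $\Vol^\eps_{g,n}=O(\xi^{2g})$. We show by induction that
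\begin{equation}\label{err}
\int\|r\|\,d\nu=O(\sigma\xi^{2g-1}).
\end{equation}

For $\chi=-1$, $r$ vanishes except on Klein bottles with a short geodesic, where $\|r\|=2\kappa$. The second relation in \eqref{klein} is quadratic in $\sqrt{s_{j+1}}$, and its discriminant gives $s_j\sinh^2(\ell_\gamma/2)\ge C^2$. So $\ell_\gamma>L/2+|\ln\sigma|$ on these surfaces. Since $\kappa\le2e^{L/2-\ell_\gamma}$, \eqref{err} follows.

For $\chi\le-2$ and $\Theta(X)=0$, we use $\|w\|=\|\rho\|=1$ to get
\[
\Big(\sum_iL_i\Big)\|r(X)\|\le\sum_{i,\Pi}|G^\eps(\Pi)|\,\|r(X\setminus\Pi)\|+\sum_{i,\Pi}|G^\eps(\Pi)|\,\Theta(X\setminus\Pi).
\]
Unfold the first sum. Only the M\"obius pieces bring a factor $\xi$, and they lower $g$ by $\frac12$. For two components we have $\|r\|\le\|r_1\|\Theta_2+\Theta_1\|r_2\|+\|r_1\|\|r_2\|$. So this sum contributes $O(\sigma\xi^{2g-1})$, by \eqref{bounds} and the induction hypothesis.

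By \eqref{key}, the second sum vanishes if the absolute values are removed. It is therefore twice the sum of the negative parts. These come from the M\"obius pieces containing a short geodesic, for which $G^\eps=-T(s)$. By \eqref{bounds} and $\Vol^\eps_{g-\frac12,n}=O(\xi^{2g-1})$, they also contribute $O(\sigma\xi^{2g-1})$. This proves \eqref{err}, and with it \eqref{eqM}.

\end{document}
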